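\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[2]{\par\medskip\noindent{\sc Step} #1. [#2]\ }

\title[Triviality of quasi-linear equations]{Triviality of quasi-linear parabolic equations with white noise in dimensions two to five}
\author{Claude}
\date{Autonomous unpublished manuscript}

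\begin{document}

\begin{abstract}
We study the quasi-linear equation $\partial_tu-a(u)\Delta u=\xi$ with space-time white noise in space dimensions $2\le d\le5$, where it is critical or supercritical. The equation is discretized on a lattice and renormalized by a local counter term. The noise is kept at full strength. We prove that every continuum limit solves a linear stochastic heat equation with constant deterministic coefficients. The only quantitative hypothesis on $a$ is uniform ellipticity: it may depend on the lattice spacing in an arbitrary way. Multiplicative noise is also allowed. The proof rests on two general tools, an ordering estimate for pairs of solutions and a rigidity principle which forces the relation between density and flux to be linear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the equation
\begin{equation}\label{eq:intro}
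\partial_tu-a(u)\Delta u=\xi\qquad\text{on }(0,\infty)\times\T^d,
\end{equation}
where $a$ takes values in an ellipticity interval $[\lambda,\lambda^{-1}]$ and $\xi$ is space-time white noise. The noise has parabolic regularity $\alpha-2$ for every $\alpha<1-\frac d2$. The equation is subcritical in the sense of Hairer \cite{Hai} if $\alpha>0$, that is, only for $d=1$. We ask what becomes of \eqref{eq:intro} when subcriticality fails.

\medskip

The subcritical problem has been studied in depth. After \cite{OW,BDH,FG} treated forcings with $\alpha>\frac23$, Otto, Sauer, Smith and Weber \cite{OSSW1} developed reconstruction and integration tools for general $\alpha>0$, and applied them to linear equations with rough coefficients for $\alpha>\frac12$. Solution theories for quasi-linear equations, including white noise in $d=1$, are given in \cite{GH,Ger,BHK,BGN}. A priori bounds and stochastic estimates in the full subcritical regime are in \cite{OSSW2,LOTT}. These works describe $u$ by a local expansion in which each instance of the noise gains $\alpha$ in homogeneity. For $d\ge2$ there is no such gain.

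\medskip

We regularize \eqref{eq:intro} on a lattice of spacing $\eps$ and let the coefficient depend on $\eps$:
\begin{equation}\label{eq:u}
\partial_tu-a_\eps(u)\Delta_\eps u=\xi_\eps+\frac1{2\eps^d}\frac{a_\eps'}{a_\eps}(u).
\end{equation}
The counter term is local, and has the form of the leading counter term of the subcritical theory \cite{GH,Ger}. It is the It\^o choice, cf.~\cite{BGN}: the function $w=\int_0^u\frac{dv}{a_\eps(v)}$ solves the It\^o equation
\begin{equation}\label{eq:w}
\partial_tw=\Delta_\eps\phi(w)+\sigma(w)\xi_\eps,
\end{equation}
where $u=\phi(w)$ and $\sigma=1/\phi'$. We call $w$ the density and $\phi(w)$ the flux.

Our main result, Theorem \ref{thm:main}, applies to \eqref{eq:w} whenever $\phi'$ and $\sigma$ take values in $[\lambda,\lambda^{-1}]$. For \eqref{eq:u} it says the following. Let $2\le d\le5$. Whatever the choice of $a_\eps$, after subtracting constants from $u$, every sequence $\eps\to0$ has a subsequence along which $u$ converges in law to the solution of
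\begin{equation}\label{eq:v}
\partial_tv-\bar a\Delta v=\nu\xi+\nu'\xi'.
\end{equation}
Here $\bar a>0$, $\nu>0$ and $\nu'\ge0$ are deterministic constants, $\xi$ is the limit of $\xi_\eps$, and $\xi'$ is an independent white noise. Thus no tuning of the bare coefficient within the ellipticity class produces a non-linear limit. This is an analogue of the triviality of $\Phi^4_d$ for $d\ge4$ \cite{Aiz,Fro,ADC}. We also give examples with $\nu'>0$. In these the limit is not a function of the driving noise, which rules out a pathwise approximation theorem.

\medskip

The closest earlier results concern the semi-linear case $\phi(w)=w$ with weak noise. For $d=2$ and noise attenuated by $|\log\eps|^{-1/2}$, pointwise statistics were identified in \cite{CSZ1,DGu,DGr1}, and Gaussian fluctuations were obtained in \cite{CSZ1,Tao,DGr2}. For $d\ge3$, Gu and Li \cite{GL} proved Gaussian fluctuations for small noise. At fixed coupling, Gaussian limits are known for two-dimensional equations of Burgers type \cite{CMT,CKM}, which have an explicit Gaussian invariant measure. For non-linear $\phi$ and constant $\sigma$, non-rigorous renormalization group calculations \cite{AV,BFLR} identify $d=2$ as the critical dimension, at which the entire function $\phi$ is renormalized. We are not aware of an earlier limit theorem for \eqref{eq:u} at full noise strength in any dimension $d\ge2$. Our argument uses no small parameter, no expansion and no invariant measure.

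\subsection{Structure of the Paper}
Sections \ref{S:pairs} and \ref{S:rig} contain the general tools. Proposition \ref{prop:ord} shows that two solutions driven by the same noise are ordered on small macroscopic scales, uniformly in $\eps$. Proposition \ref{prop:lim} deduces that, although solutions converge only to distributions, their differences converge to functions which obey an ellipticity relation. Proposition \ref{prop:rig} shows that for $d\ge2$ such a relation has to be linear. The concrete results are stated and motivated in Section \ref{S:main}. All proofs are in Sections \ref{S:pfabs} and \ref{S:pfcon}.

Several ingredients have classical origins. Ordering under a coupling is the basic tool for attractive particle systems \cite{Lig,Rez}. We quantify it by an interaction functional in the spirit of Glimm \cite{Gli}. The estimate \eqref{eq:ord3} resembles clustering for interacting diffusions \cite{CG}. The higher integrability in Lemma \ref{lem:apriori} follows Meyers \cite{Mey}. The rigidity argument exploits cheap local shifts, as do proofs of the Mermin--Wagner theorem \cite{Pfi}.

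The result has limits. We treat only the lattice regularization with the counter term in \eqref{eq:u}, we do not cover $d\ge6$, and we obtain no rate. For general coefficients we do not claim that the effective constants converge without passing to a subsequence.

\subsection{Lattice and Semigroup}
Let $\T^d=(\R/\Z)^d$, $\eps^{-1}\in\mathbb N$ and $\T^d_\eps=(\eps\Z/\Z)^d$. For a lattice function $h$ we write
\[
\int h:=\eps^d\sum_xh(x),\qquad \Delta_\eps h(x):=\eps^{-2}\sum_{y\sim x}\big(h(y)-h(x)\big).
\]
Lattice norms and convolutions refer to this normalized sum. We identify $h$ with the measure $\eps^d\sum_xh(x)\delta_x$, whose Fourier coefficients are $\hat h(k)$, $k\in\Z^d$. We set $\|h\|_{H^{-m}}^2:=\sum_k(1+|2\pi k|^2)^{-m}|\hat h(k)|^2$. For $m=3$ and $d\le5$ the weights are summable. The noise is $\xi_\eps(t,x)\,dt=\eps^{-d/2}dB_x(t)$, with independent Brownian motions $B_x$.

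Let $P_r=e^{r\Delta_\eps}$, with kernel $p_r$, and put
\[
G_r:=\int_0^rP_{r'}\,dr',\qquad n:=\int_0^1p_r(0)\,dr.
\]
Then $\Delta_\eps G_r=P_r-\mathrm{id}$, and for $d\ge2$ we have $n\to\infty$ as $\eps\to0$. For fixed $r>0$, the kernel $p_r$ converges uniformly to the kernel of $\mathsf P_r:=e^{r\Delta}$. We also use
\begin{equation}\label{eq:heat}
p_r\le p_r(0)\lesssim1+r^{-d/2},\qquad p_r\le(r'/r)^d\,p_{r'}\quad\text{for }r\le r'.
\end{equation}
The first bound is standard. For the second, recall that $p_r$ is, up to normalization, the periodization of a product of $d$ factors $e^{-z}I_k(z)$, where $z=2r/\eps^2$ and $I_k$ is the modified Bessel function. The positive function $y=zI_k'/I_k$ solves $zy'=z^2+k^2-y^2$. At a first point with $y=z-1$ we would have $z>1$ and hence $y'>1$, which is impossible. So $y>z-1$, which means that $ze^{-z}I_k(z)$ increases.

\section{Pairs of Solutions}\label{S:pairs}

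Throughout, $2\le d\le5$ and $\lambda\in(0,1)$ are fixed.

\begin{definition}
A pair of smooth functions $(\phi,\sigma)$ is admissible if
\[
\phi(0)=0,\qquad\lambda\le\phi'\le\lambda^{-1},\qquad\lambda\le\sigma\le\lambda^{-1},
\]
and all derivatives of $\phi'$ and $\sigma$ are bounded. Given $s\ge0$ and bounded deterministic functions $g(x)$ and $f(t,x)$, the solution with data $(s,g,f)$ is the solution of
\begin{equation}\label{eq:sde}
dw=\big(\Delta_\eps\phi(w)+\sigma(w)f\big)dt+\eps^{-d/2}\sigma(w)\,dB\quad\text{for }t\ge s,\qquad w(s)=g.
\end{equation}
The solution with data $(s,0,0)$ is called flat and is denoted by $w^s$.
\end{definition}

Equation \eqref{eq:sde} is a finite system with Lipschitz coefficients, so it has a unique strong solution with finite moments. All solutions are driven by the same $B$. The function $f$ amounts to a Cameron--Martin shift of the noise.

We consider times up to an arbitrary $T<\infty$. The symbol $\lesssim$ allows for constants depending on $d$, $\lambda$, $T$ and a bound for $\|g\|_\infty+\|f\|_\infty$. \emph{Constants never depend on $\eps$, or on the derivatives of $\phi'$ and $\sigma$.}

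By translation invariance, and since $\int w^s$ is a martingale, we have $\E w^s(t,x)=0$. Moreover,
\[
\E\phi(w^s(t,x))=c_\eps(t-s),\qquad\text{where }c_\eps(t):=\E\phi(w^0(t,0)).
\]
We set $\bar c_\eps:=\int_1^2c_\eps(t)\,dt$.

\begin{lemma}\label{lem:apriori}
Let $w$ be the solution with data $(s,g,f)$ and let $s\le t\le T$.
\begin{enumerate}
\item For every lattice function $\varphi$ and smooth $H$ with bounded derivatives,
\begin{equation}\label{eq:var}
\Var\int\varphi\,H(w^s(t))\le\lambda^{-2}\|\varphi\|_\infty^2\|H'\|_\infty^2\,(t-s).
\end{equation}
\item For $h=w(t)$ and for $h=\phi(w(t))-c_\eps(t-s)$,
\begin{equation}\label{eq:four}
\sup_k\E|\hat h(k)|^2\lesssim1.
\end{equation}
\item There is $p=p(d,\lambda)>2$ such that
\begin{equation}\label{eq:meyers}
\E\int_s^T\!\!\int|w|^p\lesssim n^{p/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Ordering}
For two solutions $w,w'$ we write
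\[
D:=w-w',\qquad\Pi:=\phi(w)-\phi(w'),\qquad S:=\sigma(w)-\sigma(w'),
\]
and we denote by $D_\pm$ and $\Pi_\pm$ the positive and negative parts.

\begin{proposition}[Ordering]\label{prop:ord}
There are $\delta,\kappa>0$, depending only on $d$ and $\lambda$, with the following property. Let $w,w'$ be solutions with starting times at most $s$. Let $\tau\in(0,1]$, $s+\tau\le T$ and $0<r\le\lambda\tau/2$. Then
\begin{align}
\E\sup_{s+\tau\le t\le T}\Big(\int|D(t)|\Big)^2&\lesssim_\tau1,\label{eq:ord1}\\
\E\int_{s+\tau}^T\int D_-\,P_rD_+&\lesssim_\tau r^\delta,\label{eq:ord2}\\
\E\int_{s+\tau}^T\int S^2&\lesssim_\tau n^{-\kappa}.\label{eq:ord3}
\end{align}
\end{proposition}

The point of \eqref{eq:ord1} is that the starting times may differ, in which case $D$ may initially be of size $\sqrt n$. Estimate \eqref{eq:ord2} says that $D$ essentially has one sign on the scale $\sqrt r$.

\subsection{Limits of Pairs}
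Let $\cH$ be the $\mathbb Q$-vector space spanned by the indicator functions of half-open boxes in $[0,\infty)\times\T^d$ with rational corners. It is countable. We define the closed double cone
\[
\cE:=\{(V,\vartheta V):V\in\R,\ \lambda\le\vartheta\le\lambda^{-1}\}\subset\R^2.
\]

\begin{proposition}\label{prop:lim}
Along a sequence $\eps\to0$, let $(\phi,\sigma)=(\phi_\eps,\sigma_\eps)$ be admissible. Let $(w_i)_i$ be a countable family of solutions with data $(s_i,g_{i,\eps},f_i)$, where $f_i\in\cH$ and $\sup_\eps\|g_{i,\eps}\|_\infty<\infty$. Along a subsequence,
\[
\big(w_i,\ \phi(w_i)-\bar c_\eps,\ \sigma(w_i),\ \sigma^2(w_i)\big)_i\longrightarrow\big(W_i,\Psi_i,\Sigma_{1,i},\Sigma_{2,i}\big)_i
\]
jointly in law. The first entries converge in $C([s_i,\infty);H^{-6})$ and the others in $H^{-4}_{loc}((s_i,\infty)\times\T^d)$. The means converge as distributions.

Almost surely, the following holds for all $i,j$ on $\{t>s_i\vee s_j\}$. We have $\Sigma_{1,i}=\Sigma_{1,j}$ and $\Sigma_{2,i}=\Sigma_{2,j}$. The pair $(W_i-W_j,\Psi_i-\Psi_j)$ is a function in $L^2_{loc}$ with values in $\cE$, and
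\begin{equation}\label{eq:limpair}
\partial_t(W_i-W_j)-\Delta(\Psi_i-\Psi_j)=\Sigma_{1,i}(f_i-f_j).
\end{equation}
\end{proposition}

\section{Rigidity}\label{S:rig}

The next statement does not refer to the lattice. In the application, $v^f$ is the change of density and flux caused by shifting the noise by $f$.

\begin{proposition}[Rigidity]\label{prop:rig}
Let $d\ge2$ and $s\ge0$. Let $v^f=(V^f,\Theta^f)$, $f\in\cH$, be random elements of $L^2_{loc}((s,\infty)\times\T^d;\R^2)$ with $v^0=0$. Assume the following.
\begin{enumerate}
\item Ellipticity: for all $f,f'$, the function $v^f-v^{f'}$ takes values in $\cE$.
\item Response: if $f\ge0$ vanishes for $t<t_0$, where $t_0>s$, then $v^f$ vanishes for $t<t_0$ and
\[
\lambda f\le\partial_tV^f-\Delta\Theta^f\le\lambda^{-1}f.
\]
\item Quasi-invariance: for all $f$ and all bounded Borel functionals $\Xi\ge0$,
\begin{equation}\label{eq:qi}
\E\,\Xi\big((v^{f'+f}-v^f)_{f'}\big)\le e^{\|f\|_{L^2}^2/2}\,\Big(\E\,\Xi^2\big((v^{f'})_{f'}\big)\Big)^{1/2}.
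\end{equation}
\end{enumerate}
Then almost surely, for almost every $z=(t,x)$, the set
\begin{equation}\label{eq:curve}
\cC(z):=\overline{\{v^f(z):f\in\cH\}}\subset\R^2
\end{equation}
is a full straight line through the origin, with slope $\theta(z)\in[\lambda,\lambda^{-1}]$.
\end{proposition}

\section{Triviality}\label{S:main}

\subsection{Statements of the Concrete Results}
Let $\tilde w^s$ be the solution with data $(s,1,0)$. We define the effective constants
\begin{equation}\label{eq:const}
\begin{split}
\bar a_\eps&:=\int_1^2\E\big[\phi(\tilde w^0(t,0))-\phi(w^0(t,0))\big]dt,\\
\bar\sigma_{k,\eps}&:=\int_1^2\E\,\sigma^k(w^0(t,0))\,dt,\qquad k=1,2.
\end{split}
\end{equation}
They are bounded uniformly in $\eps$; see Step 1 of the proof of Lemma \ref{lem:apriori} for $\bar a_\eps\in[\lambda,\lambda^{-1}]$. Hence they converge along a subsequence.

\begin{theorem}\label{thm:main}
Let $2\le d\le5$. Along a sequence $\eps\to0$, let $(\phi_\eps,\sigma_\eps)$ be arbitrary admissible coefficients with the same $\lambda$, and assume that the constants \eqref{eq:const} converge to $\bar a,\bar\sigma_1,\bar\sigma_2$. Let $w_\eps$ solve \eqref{eq:w} with deterministic, uniformly bounded initial data which converge as distributions to $g$. Then
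\[
\big(\xi_\eps,\ w_\eps,\ \phi_\eps(w_\eps)-\bar c_\eps\big)\longrightarrow(\xi,W,\bar aW)
\]
in law as distributions on $(0,\infty)\times\T^d$, where
\begin{equation}\label{eq:W}
\partial_tW-\bar a\Delta W=\bar\sigma_1\xi+(\bar\sigma_2-\bar\sigma_1^2)^{1/2}\xi',\qquad W(0)=g,
\end{equation}
and $\xi,\xi'$ are independent space-time white noises. The convergence of $w_\eps$ also holds in $C([0,\infty);H^{-6})$.
\end{theorem}

\begin{corollary}\label{cor:u}
Let $2\le d\le5$. Let $a_\eps:\R\to[\lambda,\lambda^{-1}]$ be smooth, with derivatives that are bounded for each fixed $\eps$. Let $u_\eps$ solve \eqref{eq:u} with initial datum $u_0\in C(\T^d)$. Every sequence $\eps\to0$ has a subsequence along which $(\xi_\eps,u_\eps-\bar c_\eps)$ converges in law to $(\xi,v)$, where $v$ solves \eqref{eq:v} with
\[
\nu=\bar a\bar\sigma_1,\qquad\nu'=\bar a(\bar\sigma_2-\bar\sigma_1^2)^{1/2},\qquad v(0)=\bar a\lim_{\eps\to0}\int_0^{u_0}\frac{dy}{a_\eps(y)}.
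\]
\end{corollary}

For periodic coefficients one can say more.

\begin{corollary}\label{cor:per}
In Corollary \ref{cor:u}, let $a_\eps=a$ be $1$-periodic and non-constant, and real analytic if $d=2$. Then every limit has
\[
\bar a=\Big(\int_0^1\frac1a\Big)^{-1}\qquad\text{and}\qquad\nu'>0.
\]
For $d\ge3$ we have $\nu=\bar a/\int_0^1a$ and $\nu'=\sqrt{\nu(1-\nu)}$, so no subsequence is needed. If the $\xi_\eps$ are cell averages of a single white noise, then no subsequence of $u_\eps-\bar c_\eps$ converges in probability.
\end{corollary}

\begin{remark}
The freedom to let the coefficients depend on $\eps$ covers other scalings. Multiplying the noise in \eqref{eq:u} by any $\gamma_\eps>0$, and the counter term by $\gamma_\eps^2$, gives the same equation for $u/\gamma_\eps$ with coefficient $a_\eps(\gamma_\eps\,\cdot)$.

Likewise, let $U$ solve the fixed system $dU=\Delta_1\phi(U)dt+\sigma(U)dB$ on $(\Z/\eps^{-1}\Z)^d$ with $U(0)=0$. Then $\eps^{1-d/2}U(t/\eps^2,x/\eps)$ solves \eqref{eq:w} with admissible coefficients. Hence all large-scale limits of this system are of Edwards--Wilkinson type, with no weak disorder assumption.
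\end{remark}

\begin{remark}
The choice $\sigma=(b_\eps/a_\eps)\circ\phi$ gives \eqref{eq:u} with multiplicative noise $b_\eps(u)\xi_\eps$ and counter term $\frac1{2\eps^d}b_\eps^2a_\eps'/a_\eps$. The theorem applies if $b_\eps$ is bounded above and below. For the unbounded choice $\sigma(w)=\beta_\eps w$, a non-Gaussian limit is known in $d=2$ for the related polymer model \cite{CSZ2}.
\end{remark}

\subsection{Heuristics for the Concrete Results}
The two parts $D_\pm$ of a difference of solutions behave like populations which diffuse, branch, and annihilate each other on contact. In lattice units, a macroscopic perturbation has density $\eps^{d/2-1}$ and is observed for a time $\eps^{-2}$. Contacts are therefore plentiful if $d<6$, and the two populations segregate. Consequently, at each macroscopic point $z$, the pairs (density, flux) of all solutions lie on a single monotone curve $\cC(z)$.

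Now shift the noise in a parabolic box of duration $\tau$, so as to move the solution along this curve by an amount of order one. The Cameron--Martin cost is $\tau^{d/2-1}$, which stays bounded as $\tau\to0$ exactly if $d\ge2$. The curve seen from the solution is a measurable function of $z$, so it hardly varies across a typical small box. A shift of bounded cost cannot change this fact. Hence the curve looks the same from different points on it, and must be a line. Its slope does not depend on the solution, and thus not on the past noise. This makes the slope deterministic.

\section{Proofs of Abstract Results}\label{S:pfabs}

\subsection{Lemma \ref{lem:apriori}}
\begin{proof}
\step1{Equations for $D_\pm$}
Let $w,w'$ be two solutions with shifts $f,f'$, and put $F:=\sigma(w)f-\sigma(w')f'$. Then $|F|\lesssim1$, $|S|\le\lambda^{-1}$, and $\Pi=\vartheta D$ with $\vartheta(t,x)\in[\lambda,\lambda^{-1}]$.

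Since $|S|\le\|\sigma'\|_\infty|D|$, the integral $\int1_{D>0}D^{-2}d\langle D\rangle$ is finite at each site. By the occupation formula and the right continuity of local times, $D(\cdot,x)$ has no local time at $0$. Tanaka's formula thus gives
\begin{equation}\label{eq:Dpm}
\begin{split}
dD_+&=(\Delta_\eps\Pi_+-K+1_{D>0}F)\,dt+\eps^{-d/2}1_{D>0}S\,dB,\\
dD_-&=(\Delta_\eps\Pi_--K-1_{D\le0}F)\,dt-\eps^{-d/2}1_{D\le0}S\,dB,
\end{split}
\end{equation}
with the annihilation rate
\[
K(x):=\eps^{-2}\sum_{y\sim x}\big(1_{D(x)>0}\Pi_-(y)+1_{D(x)\le0}\Pi_+(y)\big)\ge0.
\]
Adding the two equations, we obtain
\begin{equation}\label{eq:absD}
d|D|=(\Delta_\eps|\Pi|-2K+\tilde F)\,dt+dM,\qquad|\tilde F|=|F|,
\end{equation}
where $dM=\pm\eps^{-d/2}S\,dB$ at each site. Let $m(t):=\int|D(t)|$. The martingale $\int M$ has bracket at most $\lambda^{-2}dt$. Summing \eqref{eq:absD} over the lattice and using Doob's inequality, we find for any $t_1$ at which both solutions are defined
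\begin{equation}\label{eq:mass}
\E\Big(\sup_{[t_1,T]}m+\int_{t_1}^T\!\!\int K\Big)^2\lesssim1+\E\,m(t_1)^2.
\end{equation}
If $f=f'=0$, then $\E m$ is non-increasing. For the pair $\tilde w^0,w^0$ this gives $\E\int|D|\le1=\E\int D$. So $D\ge0$ in this case, and $\bar a_\eps\in[\lambda,\lambda^{-1}]$.

\step2{Variance}
Let $\mathcal U(t',g)$ be the expectation of $\int\varphi H(w(t))$ for the solution with data $(t',g,0)$. This is a classical solution of the backward Kolmogorov equation. Since $\E m$ is non-increasing,
\[
|\partial\mathcal U/\partial g(x)|\le\eps^d\|\varphi\|_\infty\|H'\|_\infty.
\]
By It\^o's formula, the variance in \eqref{eq:var} equals $\E\int_s^t\sum_x\eps^{-d}\sigma^2(\partial\mathcal U/\partial g(x))^2dt'$. This proves \eqref{eq:var}, and hence \eqref{eq:four} for $w^s$. The general case of \eqref{eq:four} follows from \eqref{eq:mass} for the pair $w,w^s$ with $t_1=s$.

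\step3{Higher integrability}
Put $\Lambda:=\lambda^{-1}$ and $\mathcal Th(t):=\int_s^t\Lambda\Delta_\eps P_{\Lambda(t-t')}h(t')\,dt'$. By the Fourier transform, $\mathcal T$ has norm at most $1$ on $L^2((s,T)\times\T_\eps^d)$.

By Lamberton's theorem \cite{Lam}, a self-adjoint semigroup which is contractive on all $L^q$, $1\le q\le\infty$, has maximal $L^q$ regularity for $1<q<\infty$. Applying this to the direct sum of the semigroups over all $\eps$, we see that $\mathcal T$ is bounded on $L^4$ uniformly in $\eps$. By the Riesz--Thorin theorem there is $p>2$ with $(1-\lambda^2)\|\mathcal T\|_{L^p\to L^p}\le1-\lambda^2/2$.

Duhamel's formula reads
\[
w=\mathcal T\big(\lambda\phi(w)-w\big)+P_{\Lambda(t-s)}g+\int_s^tP_{\Lambda(t-t')}\big(\sigma(w)(f+\xi_\eps)\big)dt',
\]
and $|\lambda\phi(w)-w|\le(1-\lambda^2)|w|$. So the first term can be absorbed in $L^p$. The stochastic integral has bracket at most $\lambda^{-2}\int_0^Tp_{2\Lambda t}(0)dt\lesssim n$. The Burkholder--Davis--Gundy inequality now gives \eqref{eq:meyers}.
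\end{proof}

\subsection{Proposition \ref{prop:ord}}
\begin{proof}
We keep the notation of \eqref{eq:Dpm}--\eqref{eq:mass}, and may assume $T\ge s+1$.

\step1{Regularity of the martingale}
We claim that there is a random variable $X$ with $\E X^2\lesssim1$ such that
\begin{equation}\label{eq:X}
\|P_r(M(t)-M(t'))\|_\infty\le Xr^{-4/5}
\end{equation}
for all $r\le2/\lambda$ and all $t,t'\in[s,T]$ with $|t-t'|\le r/\lambda$.

Let $r=2^{-j}$, and let $J$ be an interval of length $r$ with left end point $t_J$. At each site, $P_{r/2}M$ has bracket at most $\lambda^{-2}p_r(0)dt\lesssim r^{-d/2}dt$. By \eqref{eq:heat} we have $\|P_rh\|_\infty^q\lesssim r^{-d/2}\int|P_{r/2}h|^q$. Therefore, with $q=100$,
\[
\E\sup_{t\in J}\|P_r(M(t)-M(t_J))\|_\infty^q\lesssim r^{-d/2}\,r^{q(1/2-d/4)}\le r^{-5/2-3q/4}.
\]
After multiplication by $r^{4q/5}$, the right-hand side is $r^{5/2}$. This is summable over $j\ge0$ and over the $O(1/r)$ intervals of a partition. Let $X^q$ be a constant multiple of the corresponding random sum. General $r,t,t'$ are covered because $P_r$ contracts $L^\infty$.

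\step2{A barrier}
Set
\[
\delta:=\tfrac12(\lambda^2/2)^d\le\tfrac18,\qquad\Phi_\rho:=\rho^{-\delta}\int_{\lambda\rho}^{2\rho/\lambda}p_r\,dr.
\]
We claim that
\begin{equation}\label{eq:barrier}
\partial_\rho\Phi_\rho\ge\vartheta\Delta_\eps\Phi_\rho\qquad\text{for all }\vartheta\in[\lambda,\lambda^{-1}].
\end{equation}
Indeed,
\[
\rho^\delta(\partial_\rho-\vartheta\Delta_\eps)\Phi_\rho=\Big(\frac2\lambda-\vartheta\Big)p_{2\rho/\lambda}+(\vartheta-\lambda)p_{\lambda\rho}-\frac\delta\rho\int_{\lambda\rho}^{2\rho/\lambda}p_r\,dr.
\]
The first term is at least $\lambda^{-1}p_{2\rho/\lambda}$ and the second is non-negative. By \eqref{eq:heat}, the subtracted term is at most $\delta\frac2\lambda(2/\lambda^2)^dp_{2\rho/\lambda}=\lambda^{-1}p_{2\rho/\lambda}$.

\step3{The potential of $|D|$}
Let $t_1\ge s$, $\tau\le1$, $r\le\lambda\tau$ and $\bar m:=\sup_{[t_1,T]}m$. We claim that
\begin{equation}\label{eq:pot}
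\|G_r|D|(t)\|_\infty\lesssim r^\delta\tau^{-d}(1+X+\bar m)\qquad\text{for }t\in[t_1+\tau,T].
\end{equation}
Fix $\rho_0\le\tau$ and consider $t'\mapsto\Phi_{t+\rho_0-t'}*|D|(t')$. We use \eqref{eq:absD} with $|\Pi|=\vartheta|D|$ and $K\ge0$, together with \eqref{eq:barrier}. This gives
\[
\Phi_{\rho_0}*|D|(t)\le\Phi_\tau*|D|(t+\rho_0-\tau)+C+\int_{t+\rho_0-\tau}^t\Phi_{t+\rho_0-t'}*dM(t').
\]
The first term is $\lesssim\tau^{-d}\bar m$ by \eqref{eq:heat}. After integration by parts, the last term is the pathwise expression
\[
\Phi_\tau*\big(M(t)-M(t+\rho_0-\tau)\big)-\int_{\rho_0}^\tau\partial_\rho\Phi_\rho*\big(M(t)-M(t+\rho_0-\rho)\big)d\rho.
\]
Both $\partial_\rho\Phi_\rho$ and $\Phi_\rho/\rho$ are combinations of the kernels $p_{r'}$, $r'\in[\lambda\rho,2\rho/\lambda]$, with total weight $\lesssim\rho^{-\delta}$. By \eqref{eq:X} and $\delta<\frac15$, this expression is $\lesssim X$. Hence
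\[
\Phi_{\rho_0}*|D|(t)\lesssim\tau^{-d}(1+X+\bar m)\qquad\text{for all }\rho_0\le\tau.
\]
By Fubini's theorem, $\int_0^{r/\lambda}\rho_0^{\delta-1}\Phi_{\rho_0}\,d\rho_0\ge\log(2/\lambda^2)\int_0^rp_{r'}\,dr'$, and \eqref{eq:pot} follows.

\step4{The interaction functional}
Put $\mu(t):=1+\E m(t)^2$. For $t_1,\tau,r$ as in Step 3, we claim that
\begin{equation}\label{eq:inter}
\E\int_{t_1+\tau}^T\int D_-P_rD_+\lesssim r^\delta\tau^{-d}\mu(t_1).
\end{equation}
Consider $\mathcal B:=\int D_+G_rD_-\ge0$. By \eqref{eq:Dpm}, $D_+(x)$ and $D_-(y)$ have zero covariation for all $x,y$, including $x=y$. Moreover, $\Delta_\eps G_r=P_r-\mathrm{id}$ and $\Pi_+D_-=D_+\Pi_-=0$. Hence, up to a martingale,
\[
d\mathcal B=\Big(\int\big(D_-P_r\Pi_++D_+P_r\Pi_-\big)-\int K\,G_r|D|+O(rm)\Big)dt.
\]
Since $\Pi_\pm\ge\lambda D_\pm$ and $\mathcal B\le m\|G_r|D|\|_\infty$, the left-hand side of \eqref{eq:inter} is
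\[
\lesssim r\,\E\bar m+\E\Big[\Big(\bar m+\int_{t_1}^T\!\!\int K\Big)\sup_{[t_1+\tau,T]}\|G_r|D|\|_\infty\Big].
\]
We conclude by the Cauchy--Schwarz inequality, \eqref{eq:mass} and \eqref{eq:pot}.

\step5{Buckling}
We now prove \eqref{eq:ord1} and \eqref{eq:ord2}. We have
\[
m=\int|P_{r/2}D|+2\int\min(P_{r/2}D_+,P_{r/2}D_-),
\]
and therefore
\[
m^2\le2\int(P_{r/2}D)^2+8\int D_-P_rD_+.
\]
By \eqref{eq:four} and Parseval's identity, $\E\int(P_{r/2}D)^2\lesssim p_r(0)\lesssim r^{-d/2}$.

Let $\tau\le\frac13$. We average over $t\in[s+2\tau,s+3\tau]$ and use \eqref{eq:inter} with $t_1=s+\tau$. Since $\mu(s+3\tau)\lesssim\mu(t)$ by \eqref{eq:mass}, we obtain
\[
\mu(s+3\tau)\le Cr^{-d/2}+Cr^\delta\tau^{-d-1}\mu(s+\tau).
\]
Choose $r=(\eta\tau^{d+1})^{1/\delta}$ and set $\alpha':=d(d+1)/(2\delta)$. If $\eta>0$ is small enough, then $r\le\lambda\tau$ and
\[
(3\tau)^{\alpha'}\mu(s+3\tau)\le C_\eta+\tfrac12\tau^{\alpha'}\mu(s+\tau).
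\]
The quantity $\sup_{\tau\le1}\tau^{\alpha'}\mu(s+\tau)$ is finite for fixed $\eps$. Hence it is at most $2C_\eta$. Together with \eqref{eq:mass} this gives \eqref{eq:ord1}. Together with \eqref{eq:inter}, applied with $t_1=s+\tau/2$ and $\tau/2$ in place of $\tau$, it gives \eqref{eq:ord2}.

\step6{Clustering}
By It\^o's formula, up to a martingale,
\[
d\int DG_1D=\Big(2\int D\big((P_1-\mathrm{id})\Pi+G_1F\big)+n\int S^2\Big)dt.
\]
We test with a cut-off in time which equals $1$ on $[s+\tau,T]$ and is supported in $I:=[s+\tau/2,T+1]$. This yields
\[
n\,\E\int_{s+\tau}^T\int S^2\lesssim_\tau1+\E\int_I\int D^2.
\]
We interpolate $L^2$ between $L^1$ and $L^p$ on the product of the probability space with $I\times\T^d_\eps$. By \eqref{eq:ord1} and \eqref{eq:meyers}, the last term is $\lesssim_\tau n^{1-\kappa}$ with $\kappa=\frac{p-2}{2(p-1)}$. This proves \eqref{eq:ord3}.
\end{proof}

\subsection{Proposition \ref{prop:lim}}
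\begin{proof}
\step1{Tightness}
For $\tau\le t'\le t\le T$, we apply \eqref{eq:ord1} to the pair $w^0,w^{t-t'}$ and find $|c_\eps(t)-c_\eps(t')|\lesssim_\tau1$. Thus $c_\eps-\bar c_\eps$ is locally bounded on $(0,\infty)$, uniformly in $\eps$.

By \eqref{eq:four}, all four entries have bounded second moments in $L^2(I;H^{-3})$ for every compact $I\subset(s_i,\infty)$. This gives tightness in $H^{-4}_{loc}$, and uniform integrability.

The drift in \eqref{eq:sde} equals $\Delta_\eps(\phi(w_i)-c_\eps(t-s_i))+\sigma(w_i)f_i$. By \eqref{eq:four}, it has bounded second moment in $L^2((s_i,T);H^{-5})$. The increments of the martingale part have fourth moment $\lesssim|t-t'|^2$ in $H^{-3}$. So $w_i$ is tight in $C([s_i,T];H^{-6})$. We pass to a diagonal subsequence.

\step2{The equation}
By \eqref{eq:ord3} and $n\to\infty$, the difference $\sigma(w_i)-\sigma(w_j)$ tends to zero in mean square, locally in $\{t>s_i\vee s_j\}$. So $\Sigma_{k,i}=\Sigma_{k,j}$ for $k=1,2$, and the martingale in the equation for $w_i-w_j$ vanishes in the limit. Since $f_i,f_j$ are step functions, we obtain \eqref{eq:limpair}.

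\step3{Approximate ellipticity}
Fix a compact interval $I\subset(s_i\vee s_j,\infty)$. Put $V_r:=\mathsf P_r(W_i-W_j)$ and $\Theta_r:=\mathsf P_r(\Psi_i-\Psi_j)$. We claim that for small $r$,
\begin{equation}\label{eq:approx}
\Theta_r=\vartheta_rV_r+E_r,\qquad\lambda\le\vartheta_r\le\lambda^{-1},\qquad\E\|E_r\|^2_{L^2(I\times\T^d)}\lesssim_Ir^\delta.
\end{equation}
On the lattice we have $\lambda D_\pm\le\Pi_\pm\le\lambda^{-1}D_\pm$. Hence, pointwise on $\T^d$,
\[
\dist\big(\mathsf P_r\Pi,\ [\lambda,\lambda^{-1}]\,\mathsf P_rD\big)\le\lambda^{-1}\min(\mathsf P_rD_+,\mathsf P_rD_-).
\]
Let $\mathcal J(D,\Pi)$ be the square of the $L^2(I\times\T^d)$-norm of the left-hand side. By the uniform convergence of $p_{2r}$,
\[
\lambda^2\mathcal J\le\int_I\Big(\int D_-P_{2r}D_++o(1)\,m^2\Big)dt.
\]
So $\limsup_{\eps\to0}\E\mathcal J\lesssim_Ir^\delta$, by \eqref{eq:ord1} and \eqref{eq:ord2}.

The functional $\mathcal J$ is lower semicontinuous for the topologies at hand. Indeed, convergence of $D$ in $C(I;H^{-6})$ implies uniform convergence of $\mathsf P_rD$. For fixed $D$, the functional $\mathcal J^{1/2}$ is the $L^2$-distance of $\mathsf P_r\Pi$ to a closed bounded convex set. Thus the bound passes to the limit, which is \eqref{eq:approx}.

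\step4{The differences are functions}
By \eqref{eq:limpair}, $\partial_tV_r-\Delta\Theta_r$ is bounded. Testing with $(1-\Delta)^{-1}V_r$ and using \eqref{eq:approx}, we obtain
\[
\frac d{dt}\|V_r\|_{H^{-1}}^2+\lambda\|V_r\|_{L^2}^2\lesssim\|V_r\|_{H^{-1}}^2+\|E_r\|_{L^2}^2+1.
\]
We multiply by $\zeta^3$, where $\zeta$ is a cut-off in time supported in $I$. We then use
\[
\zeta^2\|V_r\|_{H^{-1}}^2\le\big(\zeta^3\|V_r\|_{L^2}^2\big)^{2/3}\|V_r\|_{H^{-3}}^{2/3}
\]
and Young's inequality to obtain
\[
\E\int\zeta^3\|V_r\|_{L^2}^2\,dt\lesssim_\zeta\E\int_I\big(\|V_r\|_{H^{-3}}^2+\|E_r\|_{L^2}^2+1\big)dt.
\]
By \eqref{eq:four} and \eqref{eq:approx}, the right-hand side is bounded as $r\to0$. By \eqref{eq:approx}, the same bound then holds for $\Theta_r$. Monotone convergence shows that both differences belong to $L^2_{loc}$. Letting $r\to0$ in \eqref{eq:approx}, we find that they take values in $\cE$.
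\end{proof}

\subsection{Proposition \ref{prop:rig}}
\begin{proof}
Fix dyadic rationals $s<s_1<T$. For $\tau=4^{-j}$ with $j$ large, we tile $O:=[s_1,T)\times\T^d$ by boxes $Q$ of duration $\tau$ and side length $\sqrt\tau$. For $z=(t,x)$ we write $z^-:=(t-\tau,x)$. Fix a rational $\beta\in(0,1]$ and let
\[
f_Q:=\beta\tau^{-1}1_Q\in\cH,\qquad\text{so that}\qquad\|f_Q\|_{L^2}^2=\beta^2\tau^{d/2-1}\le1.
\]

\step1{Size of the response}
We claim that there are constants $c,C>0$, depending only on $d$ and $\lambda$, such that the random set
\[
A_Q:=\{z\in Q:c\beta\le|v^{f_Q}(z)|\le C\beta\}
\]
almost surely satisfies $|A_Q|\ge c|Q|$.

Write $v^{f_Q}=(V,\Theta)$ and $F:=\partial_tV-\Delta\Theta$. By hypotheses (1) and (2), $\Theta=\vartheta V$ with $\vartheta\in[\lambda,\lambda^{-1}]$, and $\lambda f_Q\le F\le\lambda^{-1}f_Q$. Test the equation with a bump function on $Q$ which satisfies $|\partial_t\varphi|+|\Delta\varphi|\lesssim\tau^{-1}$. This gives $\fint_Q|V|\gtrsim\beta$.

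Next let $N:=(1-\tau\Delta)^{-1}V$, and note that $\|N\|_{L^2}^2\le\langle V,N\rangle$. Then
\[
\frac\tau2\frac d{dt}\langle V,N\rangle=\langle\Theta,N-V\rangle+\tau\langle F,N\rangle\le-\frac\lambda2\|V\|_{L^2}^2+C\langle V,N\rangle+\tau^2\|F\|_{L^2}^2.
\]
Since $V$ vanishes before $Q$, Gronwall's lemma on the time interval of $Q$ gives $\int_QV^2\lesssim\tau^2\|f_Q\|_{L^2}^2=\beta^2|Q|$. The lower bound on the first moment and the upper bound on the second imply the claim.

\step2{Continuity in the mean}
For non-empty closed sets $\cC,\cC'\subset\R^2$, let
\[
\varrho(\cC,\cC'):=\sup_{y\in\R^2}e^{-|y|}\,|\dist(y,\cC)-\dist(y,\cC')|.
\]
This is a metric, and $\varrho\le1$ on sets containing the origin. The map
\[
z\mapsto e^{-|\cdot|}\dist(\cdot,\cC(z))\in C_0(\R^2)
\]
is bounded, and it is measurable because $\cH$ is countable. Translations are continuous in $L^1$. Hence the numbers
\[
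\omega_Q:=\E\fint_Q\varrho\big(\cC(z),\cC(z^-)\big)dz
\]
satisfy $\sum_Q|Q|\omega_Q\to0$ as $\tau\to0$.

\step3{Shifting the noise}
Since $\cH$ is a group, the set \eqref{eq:curve} built from the family $(v^{f'+f_Q}-v^{f_Q})_{f'}$ is
\[
\cC_Q(z):=\cC(z)-v^{f_Q}(z).
\]
Therefore \eqref{eq:qi} gives $\E\fint_Q\varrho(\cC_Q(z),\cC_Q(z^-))dz\le2\omega_Q^{1/2}$. For $z\in Q$ we have $\cC_Q(z^-)=\cC(z^-)$, by hypothesis (2). The triangle inequality and Step 2 now yield
\begin{equation}\label{eq:shift}
\sum_Q\E\int_Q\varrho\big(\cC(z)-v^{f_Q}(z),\cC(z)\big)dz\le\sum_Q|Q|\big(\omega_Q+2\omega_Q^{1/2}\big)\longrightarrow0.
\end{equation}

\step4{Conclusion}
Consider the bounded measurable random function
\[
h(z):=\min\{\varrho(\cC(z)-y,\cC(z)):c\beta\le|y|\le C\beta\},
\]
which does not depend on $\tau$. Let $h_Q$ be its average over $Q$. By Step 1,
\[
c\int_Qh\le|A_Q|h_Q\le\int_Q\varrho(\cC-v^{f_Q},\cC)+\int_Q|h-h_Q|.
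\]
We sum over $Q$ and take expectations. The right-hand side tends to zero as $\tau\to0$, by \eqref{eq:shift} and the $L^1$-convergence of dyadic averages. Hence $h=0$ almost everywhere on $O$, almost surely.

This holds for every rational $\beta\in(0,1]$. So for almost every $z$, the closed subgroup $\{y\in\R^2:\cC(z)-y=\cC(z)\}$ contains arbitrarily small non-zero elements. It therefore contains a line $\ell$ through the origin. Since $0\in\cC(z)\subset\cE$, we have $\ell\subset\cC(z)$, and the slope of $\ell$ lies in $[\lambda,\lambda^{-1}]$.

Finally, $\cE$ meets the vertical axis only at the origin. Consequently,
\begin{equation}\label{eq:maximal}
y-\ell\subset\cE\quad\Longrightarrow\quad y\in\ell.
\end{equation}
By hypothesis (1), this applies to every $y\in\cC(z)$. Thus $\cC(z)=\ell$.
\end{proof}

\section{Proofs of Concrete Results}\label{S:pfcon}

\subsection{Theorem \ref{thm:main}}
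\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the claimed convergence holds. We apply Proposition \ref{prop:lim} to the following countable family: the solution $w_\eps$ of the theorem, the solutions $w^{s,f}$ with data $(s,0,f)$, and the solutions $\tilde w^s$. Here $s\ge0$ is rational and $f\in\cH$. We denote the limits of density and flux by $(W,\Psi)$, $(W^{s,f},\Psi^{s,f})$ and $(\tilde W^s,\tilde\Psi^s)$, and we omit the superscript $f$ when $f=0$. We may also assume that $c_\eps-\bar c_\eps$, and the three integrands in \eqref{eq:const}, converge weakly-$*$ in $L^\infty_{loc}(0,\infty)$.

\step1{All solutions lie on one line}
Fix $s$. We check the hypotheses of Proposition \ref{prop:rig} for
\[
v^f:=(W^{s,f}-W^s,\ \Psi^{s,f}-\Psi^s).
\]
Hypothesis (1) is part of Proposition \ref{prop:lim}. Hypothesis (2) follows from \eqref{eq:limpair}, from $\lambda\le\Sigma_{1,i}\le\lambda^{-1}$, and from the fact that $w^{s,f}=w^s$ until $f$ is switched on.

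For hypothesis (3), note that $w^{s,f'+f}$ is obtained from $w^{s,f'}$ by replacing $dB$ with $dB+\eps^{d/2}f\,dt$. The Cameron--Martin density of this shift has second moment $\exp(\iint f^2)$, which converges to $\exp\|f\|_{L^2}^2$. By the Cauchy--Schwarz inequality and passage to the limit, \eqref{eq:qi} holds for bounded continuous functionals. It extends to bounded Borel functionals by approximation in $L^2$ of the sum of the two laws.

We thus obtain a random slope $\theta^s$ on $\{t>s\}$. Let $(W_i,\Psi_i)$ be any member of the family. By Proposition \ref{prop:lim}, the point $y=(W_i-W^s,\Psi_i-\Psi^s)(z)$ satisfies $y-\cC(z)\subset\cE$ for almost every $z$. So \eqref{eq:maximal} gives
\begin{equation}\label{eq:line}
\Psi_i-\Psi^s=\theta^s\,(W_i-W^s)\qquad\text{on }\{t>s\vee s_i\}.
\end{equation}
Applying \eqref{eq:line}, with base time $0$, to the members $(W^{s,f},\Psi^{s,f})$ and taking differences, we find that $\theta^s=\theta^0$ on $\{t>s\}$.

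\step2{The coefficients are constant}
Let $Y$ be one of the three bounded random fields $\theta^0$, $\Sigma_1$, $\Sigma_2$, where $\Sigma_k$ denotes the limit of $\sigma^k(w_\eps)$.

The restriction of $Y$ to $\{t<s\}$ is a measurable function of limits of fields which depend only on the noise before time $s$. By Step 1 and Proposition \ref{prop:lim}, the restriction to $\{t>s\}$ is a measurable function of the limits built from $(w^{s,f})_f$. These solutions depend only on the noise after time $s$. Independence is preserved under convergence in law, so the two restrictions are independent.

Split $\iint\varphi Y$, for a test function $\varphi$, into time slabs of rational length $\tau$. The contributions are uncorrelated, so the variance is $O(\tau)$. Hence $Y$ is deterministic.

We now take expectations in \eqref{eq:line} for $(\tilde W^s,\tilde\Psi^s)$. Since $\E(\tilde W^s-W^s)=1$, we find $\theta^0(t,x)=b(t-s)$ on $\{t>s\}$, where $b$ is the weak-$*$ limit of the integrand which defines $\bar a_\eps$. This holds for every rational $s\ge0$. So $b$ is constant, and $\theta^0=\bar a$. In the same way, $\Sigma_k=\bar\sigma_k$.

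\step3{Identification of the flux}
We claim that $R:=\Psi-\bar aW$ vanishes. By \eqref{eq:line}, $R=\Psi^s-\bar aW^s$ on $\{t>s\}$ for every rational $s$. We apply \eqref{eq:var} with $H=\phi-\bar a\,\mathrm{id}$ to each Fourier mode and use Fatou's lemma. This gives
\[
\E\int_s^{s+\tau}\|R-\E R\|_{H^{-3}}^2\,dt\lesssim\tau^2.
\]
Since $R-\E R\in L^2_{loc}((0,\infty);H^{-3})$, we may sum over consecutive intervals and let $\tau\to0$. Thus $R=\E R$.

Next, $\E R(t)=c(t-s)$ on $\{t>s\}$, where $c$ is the weak-$*$ limit of $c_\eps-\bar c_\eps$. Again $s$ is arbitrary, so $c$ is constant. Since $\int_1^2c=0$, the claim follows.

\step4{Identification of the noise}
Consider the martingales $\int_0^t\xi_\eps$ and $\int_0^t\sigma(w_\eps)\xi_\eps$, which are tight in $C([0,\infty);H^{-6})$. When they are tested with $\varphi$ and $\varphi'$, their brackets are
\[
\int_0^t\!\!\int\varphi\varphi'\sigma^k(w_\eps),\qquad k=0,1,2.
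\]
By Step 2 these converge in probability to $t\,\bar\sigma_k\int\varphi\varphi'$, where $\bar\sigma_0:=1$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK},
\[
\big(\xi_\eps,\ \sigma(w_\eps)\xi_\eps\big)\longrightarrow\big(\xi,\ \bar\sigma_1\xi+(\bar\sigma_2-\bar\sigma_1^2)^{1/2}\xi'\big)
\]
in law, with independent white noises $\xi,\xi'$. Along a further subsequence this convergence is joint with the previous ones.

We pass to the limit in \eqref{eq:w} and use $\Psi=\bar aW$. This shows that $W$ solves \eqref{eq:W} for $t>0$. Moreover, $W\in C([0,\infty);H^{-6})$ and $W(0)=g$. These properties determine $W$ from $(\xi,\xi')$, which completes the proof.
\end{proof}

\subsection{Corollaries \ref{cor:u} and \ref{cor:per}}
\begin{proof}[Proof of Corollary \ref{cor:u}]
Let $\phi$ be the inverse of $u\mapsto\int_0^udy/a_\eps(y)$, and let $\sigma:=1/\phi'$. This pair is admissible, with $\phi'=a_\eps\circ\phi$ and $\phi''=(a_\eps'a_\eps)\circ\phi$. If $w$ solves \eqref{eq:w}, It\^o's formula gives for $u=\phi(w)$
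\[
\partial_tu=\phi'(w)\big(\Delta_\eps u+\sigma(w)\xi_\eps\big)+\tfrac12\eps^{-d}(\phi''\sigma^2)(w),
\]
which is \eqref{eq:u}. The initial data $\int_0^{u_0}dy/a_\eps$ are bounded and equicontinuous. So they converge along a subsequence, as do the constants \eqref{eq:const}. Now apply Theorem \ref{thm:main} and set $v=\bar aW$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:per}]
Let $L:=\int_0^11/a$. Then $\sigma$ is $L$-periodic and $\phi(\cdot+L)=\phi+1$, so $w^0+L$ is also a solution. By Theorem \ref{thm:main}, $\phi(w)-\bar c_\eps-\bar aw\to0$ in probability for both solutions. Subtracting, we get $\bar aL=1$.

Let $\mu_\eps$ be the law of $w^0(t,0)$ modulo $L$, with $t$ uniformly distributed in $[1,2]$. Let $\mu$ be a limit point, so that $\bar\sigma_k=\int\sigma^kd\mu$. It\^o's formula for $\int(w^0)^2$ bounds the expected time integral of the discrete Dirichlet energy by $C\eps^{-d}$. Hence $\E\int_0^2\int(\Delta_\eps\phi(w^0))^2\lesssim\eps^{-d-2}$. For smooth $L$-periodic $H$, It\^o's formula for $H(w^0)$ then gives
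\[
\Big|\int H''\sigma^2d\mu_\eps\Big|\lesssim\eps^{d/2-1}\|H'\|_\infty+\eps^d\|H\|_\infty.
\]

For $d=2$, the derivative of $\sigma^2\mu$ is therefore a finite measure, so $\mu$ is absolutely continuous. The level sets of $\sigma$ are finite modulo $L$. Hence $\nu'^2=\bar a^2\Var_\mu\sigma>0$.

For $d\ge3$, the measure $\sigma^2\mu$ is a multiple of $dw$. In the variable $u$, this means that $\mu$ is proportional to $a\,du$. Thus $\bar\sigma_1=1/\int_0^1a$ and $\bar\sigma_2=L/\int_0^1a$. It follows that $\nu=\bar a/\int_0^1a<1$ and $\nu^2+\nu'^2=\nu$.

Finally, a limit $v$ in probability would be a function of $\xi$. By \eqref{eq:v} and $\nu'>0$, so would $\xi'$. This contradicts the independence of $\xi$ and $\xi'$.
\end{proof}

\end{document}
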